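\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Sg}{\Sigma}
\newcommand{\Na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hM}{\hat M}
\newcommand{\bg}{\mathbf g}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
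\title[Spacetime positive mass theorem with corners and creases]{On the Spacetime Positive Mass Theorem with Corners and Creases in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $E\geq|P|$ for asymptotically flat initial data sets with $g\in C^0\cap W^{1,n}$ and $k\in L^n$ which satisfy the dominant energy condition in the sense of distributions. The dimension $n\geq3$ is arbitrary and there is no spin or homological assumption. The data may have weakly trapped boundary, and creases along which two sides meet at a hyperbolic angle. When $g\in W^{1,p}$ and $k\in L^p$ with $p>n$, we also settle the case of equality: the manifold is $\R^n$, and the data lie in Minkowski space if $E=0$ and in a pp-wave if $E=|P|>0$. The results apply in particular to corners along piecewise smooth hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
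According to the spacetime positive mass theorem, the ADM energy and momentum of a complete asymptotically flat initial data set $(M^n,g,k)$ with the dominant energy condition satisfy $E\geq|P|$. For smooth data it goes back to Schoen and Yau \cite{SY} and, on spin manifolds, to Witten \cite{W,PT}. Eichmair, Huang, Lee and Schoen \cite{EHLS} proved it for $n\leq7$. The remaining dimensions were recently treated by Brendle and Wang \cite{BW1,BW2} and by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ}. Following \cite{BC,HL1,HL2}, Hirsch and Zhang \cite{HZ} and Hirsch and Huang \cite{HH} showed that smooth data with $E=|P|$ lie in a pp-wave.

Gluing produces data which are not smooth. For $k\equiv0$, corners were studied in \cite{M,ST}, and distributional scalar curvature in \cite{LL,Haf,LLS}. For general $k$, Tsang \cite{T} used the spacetime harmonic functions of \cite{HKK} to treat corners along a piecewise smooth surface, under the condition
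\begin{equation}\label{corner}
H_--H_+\geq|\omega_--\omega_+|.
\end{equation}
Here $\nu$ is the unit normal pointing from the side $-$ to the side $+$, $H$ is the mean curvature, $\pi=k-(\tr_gk)g$ and $\omega=\pi(\cdot,\nu)$. His theorem needs $n=3$ and the vanishing of a relative second homology group. On spin manifolds, Shibuya \cite{Sh} allowed a distributional energy condition, and Kazaras, Khuri and Lin \cite{KKL} allowed a boost along a smooth hypersurface $\Sg$. To state their condition, put $\beta=k(\cdot,\nu)|_{T\Sg}$ and, for $f\in C^\infty(\Sg)$,
\[
H^f=H\cosh f+\tr_\Sg k\,\sinh f,\qquad
\omega^f=\beta+df-(H\sinh f+\tr_\Sg k\,\cosh f)\,\nu^\flat .
\]
These are the values of $H$ and $\omega$ on a slice through $\Sg$ which is tilted by the hyperbolic angle $f$. The crease condition of \cite{KKL} is
\begin{equation}\label{crease}
H^f_--H_+\geq|\omega^f_--\omega_+|.
\end{equation}
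Without spin, Jang and Wood \cite{JW} proved $E\geq|P|$ in all dimensions for a smooth corner satisfying \eqref{corner} and, in addition, $\tr_\Sg k_-=\tr_\Sg k_+$. We remove the spin, homology and trace assumptions together. Definitions are given in Section \ref{prelim}.

\begin{thm}\label{main}
Let $3\leq n\leq p<\infty$. Let $(M^n,g,k)$ be an asymptotically flat initial data set of class $W^{1,p}$ with crease $\Sg$, where $\Sg$ and $\p M$ may be empty. Assume that
\begin{enumerate}
\item the dominant energy condition holds on $M\setminus\Sg$ in the sense of distributions,
\item \eqref{crease} holds on $\Sg$ for some $f\in C^\infty(\Sg)$,
\item each component of $\p M$ is weakly trapped.
\end{enumerate}
Then $E\geq|P|$ for every end.
\end{thm}

\begin{thm}\label{rigid}
Suppose in addition that $p>n$ and that $E=|P|$ for some end. Then $M$ is diffeomorphic to $\R^n$, and one of the following holds.
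\begin{itemize}
\item[(i)] $E=0$, and $(M,g,k)$ embeds in Minkowski space as an entire spacelike graph.
\item[(ii)] $E>0$, and $(M,g,k)$ embeds in a pp-wave with metric of class $W^{1,p}_{loc}$ which satisfies the dominant energy condition. In this case the decay rate satisfies $q\leq n-3$, so $n\geq5$.
\end{itemize}
The embedding is isometric and Lipschitz. On each side of $\Sg$ it is of class $W^{2,p}_{loc}$ and has second fundamental form $k$.
\end{thm}

The threshold $n-3$ cannot be lowered, by the smooth examples in \cite[Theorem 1.4]{HZ}. Condition \eqref{corner} is a special case of the distributional energy condition (Section \ref{cc}), so we obtain the following.

\begin{cor}\label{cor}
Let $(M^n,g,k)$, $n\geq3$, be asymptotically flat with weakly trapped, possibly empty, boundary. Suppose $g$ is Lipschitz, $k$ is bounded, and both are smooth up to either side of a compact piecewise smooth hypersurface in the interior. If the dominant energy condition holds off this hypersurface and \eqref{corner} holds on its faces, then $E\geq|P|$. If $E=|P|$, the conclusions of Theorem \ref{rigid} hold.
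\end{cor}

Earlier results on equality were more restrictive. In \cite{T} the embedding is obtained when $n=3$ and $E=0$, under the homology assumption. In \cite{KKL} it is obtained for spin data with $q>n-3$ and additional asymptotic regularity. The equality case is not treated in \cite{JW}, and \cite{HH} requires $(g,k)\in C^5\times C^4$ and $\p M=\emptyset$.

Theorem \ref{main} is reduced to the smooth theorem by mollification and a conformal change, as in \cite{M}. Equations of the form $-\Delta u=|k||\Na u|+\cdots$ were used for such changes in \cite{J,JW}. We need estimates which depend on $k$ essentially only through its $L^n$ norm, and a nonlinear jump condition at the crease. Boosted fill-ins, which we use to remove the boundary, also appear in \cite{EKM}.

For Theorem \ref{rigid}, a quantitative form of Theorem \ref{main} yields a causal Killing field. This follows the Lagrange multiplier method of Huang and Lee \cite{HL1,HL2}, with the modified constraint operator of \cite{CH}; causality of the multiplier for smooth data is due to \cite{HH}. In place of the maximum principle and the leafwise arguments of \cite{HH}, we use two integral identities which make sense for $W^{1,p}$ metrics. They show that $M\cong\R^n$. Then $M$ is spin, and we can pass to parallel spinors as in \cite{BC,HZ}.

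\begin{rem}
We do not settle the equality case at the endpoint $p=n$. Creases with $f\neq0$ are required to be smooth and disjoint from the remaining singularities. The explicit lower bound for $E-|P|$ in \cite{T} comes from three dimensional level sets, and we do not extend it. For $n\geq8$ we rely on the smooth theorem in the preprints \cite{BW1,BW2,HKLZ}.
\end{rem}

Section \ref{prelim} fixes the setting. Section \ref{sing} contains the constructions which remove singularities, and Section \ref{restore} the conformal change. Theorem \ref{main} is proved in Section \ref{pfmain}. The Killing field, the parallel spinors and the topology of $M$ are the subjects of Sections \ref{killing}, \ref{spinors} and \ref{topology}. Theorem \ref{rigid} is proved in Section \ref{pfrigid}.

\section{Preliminaries}\label{prelim}
\subsection{Asymptotically flat initial data sets}
Let $M^n$ be connected, with compact boundary. Let $\Sg$ be a smooth closed two-sided hypersurface in its interior, not necessarily connected. Let $\hM$ be the manifold with boundary obtained by cutting $M$ along $\Sg$.

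\begin{defn}
An initial data set of class $W^{1,p}$ with crease $\Sg$ consists of a Riemannian metric $g\in C^0\cap W^{1,p}_{loc}$ and a symmetric tensor $k\in L^p_{loc}$ on $\hM$. We require that the two metrics induced on $\Sg$ agree, and that $g$ and $k$ are smooth up to $\p\hM$ outside a compact subset $K_0$ of the interior of $\hM$.
\end{defn}

Put $\mu=\frac12(R_g+(\tr_gk)^2-|k|^2)$ and $J=\dv_g\pi$. The data set is \emph{asymptotically flat} if the complement of a compact set consists of finitely many ends $\R^n\setminus B$, on which $\mu$ and $J$ are integrable and
\[
g_{ij}-\delta_{ij}=O^2(r^{-q}),\qquad k_{ij}=O^1(r^{-1-q}),\qquad r=|x|,\quad q>\tfrac{n-2}2 .
\]
Here $O^m$ includes the corresponding decay of $m$ derivatives. We may assume $q<n-2$. With $s_n=(n-1)|\mathbb S^{n-1}|$,
\[
E=\frac1{2s_n}\lim_{r\to\infty}\int_{S_r}(g_{ij,i}-g_{ii,j})\frac{x^j}r,\qquad P_i=\frac1{s_n}\lim_{r\to\infty}\int_{S_r}\pi_{ij}\frac{x^j}r .
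\]

Let $\theta^\pm=H\pm\tr_\Sg k$ for a hypersurface $\Sg$. On $\p M$ we let $\nu$ point into $M$. A component of $\p M$ is \emph{weakly trapped} if $\theta^+\leq0$ on it or $\theta^-\leq0$ on it. We write $\theta$ for the expansion in question.

We may pass to the orientation cover and cut off all ends but one along large coordinate spheres, which are trapped. Thus in both theorems \emph{we assume that $M$ is orientable and has one end}. (In Theorem \ref{rigid}, the conclusion $\p M=\emptyset$ shows that nothing was cut off.)

In coordinates, each component of $(\mu,J)$ has the form
\begin{equation}\label{structure}
A(x,g)\,\p U+Q(x,g,U),\qquad U=(\p g,k),
\end{equation}
with $Q$ at most quadratic in $U$. So $(\mu,J)$ is a distribution which can be multiplied by, and tested against, functions in $C^0\cap W^{1,p}$. A pair $(T_0,T_1)$, consisting of a scalar and a one-form of this kind, is \emph{causal} if
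\[
\int(T_0N+T_1(X))\,dV\geq0
\]
for all compactly supported $(N,X)$ with $N\geq|X|$. It is then a measure with $|T_1|\leq T_0$. The \emph{dominant energy condition} says that $(\mu,J)$ is causal.

If $p>n$, then locally $W^{1,p}$ is an algebra which multiplies $W^{-1,p}$, and $L^{p/2}\subset W^{-1,p}$. Hence curvature is a smooth map from $W^{1,p}$ metrics, of any signature, to $W^{-1,p}$. The tensor identities used below extend to such metrics by approximation.

We also use the commutator lemma \cite[Lemma II.1]{DL}. If $a\in W^{1,p}$, $U\in L^p$ and $\rho_\eps$ is a standard mollifier, then
\begin{equation}\label{commutator}
a\,\p(U*\rho_\eps)-(a\,\p U)*\rho_\eps\to0\quad\text{in }L^{p/2}_{loc}.
\end{equation}

\subsection{Corners and creases}\label{cc}
Let $(g,k)$ be as in Corollary \ref{cor}. It is of class $W^{1,p}$ for every $p$, with empty crease. In Fermi coordinates along a face, $(\mu,J)$ is the sum of its classical value and the surface measure with density $(H_--H_+,\ \omega_+-\omega_-)$; compare \cite{M,LL}. This density is causal exactly when \eqref{corner} holds.

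The edges have zero $\mathcal H^{n-1}$ measure. So there are cutoffs $0\leq\zeta_j\leq1$ vanishing near them, with $\zeta_j\to1$ a.e.\ and $\|\Na\zeta_j\|_{L^1}\to0$. Since $U$ is bounded, \eqref{structure} shows that $\zeta_j(\mu,J)\to(\mu,J)$. Thus $(\mu,J)$ is causal, and Corollary \ref{cor} follows from the two theorems.

At a crease put $a^\pm=e^{\pm f}\theta^\pm_--\theta^\pm_+$. Then \eqref{crease} is equivalent to
\begin{equation}\label{nullform}
a^+\geq0,\qquad a^-\geq0,\qquad a^+a^-\geq|\beta_-+df-\beta_+|^2 .
\end{equation}

Let $\cT=\R\vec n\oplus T\hM$ carry the Lorentzian metric with $\la\vec n,\vec n\ra=-1$ and the connection
\[
D(N\vec n+X)=(dN+k(X,\cdot))\,\vec n+\Na X+Nk .
\]
We make $\cT$ a bundle over $M$ by identifying
\[
\vec n_+=\cosh f\,\vec n_-+\sinh f\,\nu_-,\qquad \nu_+=\sinh f\,\vec n_-+\cosh f\,\nu_- .
\]
If $Y=(N,X)$ is given on the side $+$, then $Y^f=(N^f,X^f)$ denotes its components on the side $-$.

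Let $p>n$, and let $Z$ be a parallel section of a tensor or spinor bundle of $\cT$. Then $|\Na|Z||\leq C|k||Z|$. So either $Z\equiv0$, or $\log|Z|\in W^{1,p}_{loc}$ and $Z$ vanishes nowhere. Moreover $Z$ tends to a limit at infinity at the rate $O(r^{-q})$, and $Z\equiv0$ if this limit is zero.

If $N>0$ and $\mathcal L_Xg=-2Nk$, the \emph{Killing development} of $Y=(N,X)$ is the metric
\[
\bg=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)
\]
on $\R\times\hM$. It has the Killing field $\p_t=Y$ and induces $(g,k)$ on $\{t=0\}$. Its Einstein tensor $\bG$ satisfies $\bG(\vec n,\vec n)=\mu$ and $\bG(\vec n,\cdot)|_{T\hM}=J$.

A \emph{pp-wave} is a Lorentzian manifold with a parallel null vector field $Y$ such that $\mathbf{Rm}(Z,Z')=0$ whenever $Z,Z'\perp Y$. For smooth metrics this is equivalent to the local form $2\,du\,dt+F(u,y)\,du^2+|dy|^2$.

\subsection{Conformal changes}
Let $\tilde g=e^{2\phi}g$ and $\tilde k=e^\phi k$. Then
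\begin{equation}\label{conf}
\begin{gathered}
e^{2\phi}\tilde\mu=\mu-(n-1)\Delta\phi-\tfrac{(n-1)(n-2)}2|\Na\phi|^2,\qquad
e^\phi\tilde J=J+(n-1)k(\Na\phi,\cdot),\\
e^\phi\tilde\theta^\pm=\theta^\pm+(n-1)\p_\nu\phi,\qquad\tilde\beta=\beta .
\end{gathered}
\end{equation}
If $e^\phi=u^{2/(n-2)}$, the terms added to $(\mu,J)$ on the right are $c_nu^{-1}(-\Delta u,\,k(\Na u,\cdot))$, where $c_n=\frac{2(n-1)}{n-2}$.

\subsection{The smooth theorem}
Call an end \emph{regular} if $(g-\delta,k)\in C^{6,\alpha}_{-q}\times C^{5,\alpha}_{-1-q}$ and $\mu,J\in C^{0,\alpha}_{-n-q_0}$ for some $\alpha\in(0,1)$ and $q_0>0$.

\begin{thm}[{\cite[Theorem 1.2]{HKLZ}; see also \cite{EHLS,BW2}}]\label{smooth}
A smooth complete initial data set without boundary, with one regular asymptotically flat end and the dominant energy condition, has $E\geq|P|$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{LLU}}]\label{density}
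Let $(M,g,k)$ be smooth, complete and asymptotically flat, with the dominant energy condition. There are $C^{2,\alpha}\times C^{1,\alpha}$ data on $M$ with the dominant energy condition which are vacuum with harmonic asymptotics near infinity, and whose energy and momentum are arbitrarily close to $(E,P)$.
\end{thm}

In harmonic asymptotics the vacuum constraints form a semilinear elliptic system. So the end produced by Theorem \ref{density} is smooth and regular.

\section{Removing singularities}\label{sing}
\begin{lma}\label{mollify}
Let $O$ be a relatively compact neighbourhood of $K_0$ in the interior of $\hM$. There are smooth data $(g_\eps,k_\eps)$, equal to $(g,k)$ outside $O$, which converge to $(g,k)$ in $(C^0\cap W^{1,p})\times L^p$ and have the following property. If $(\mu,J)-\cR$ is causal on $O$, with $\cR\in L^{p/2}$, then
\[
\limsup_{\eps\to0}\big\|(|J_\eps|-\mu_\eps)_+\big\|_{L^{p/2}(O)}\leq2\|\cR\|_{L^{p/2}(O)} .
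\]
\end{lma}
\begin{proof}
Fix a smooth metric $\mathring g$. Let $b(g)$ be the positive $\mathring g$-symmetric endomorphism with $g(b\,\cdot,b\,\cdot)=\mathring g$. The pair $\cG(g,k)=(\mu,J\circ b(g))$ still has the form \eqref{structure}, and its causality is measured by the fixed metric $\mathring g$.

Take a partition of unity $\chi_0,\dots,\chi_m$, with $\chi_0=0$ near $K_0$ and the other $\chi_l$ supported in charts inside $O$. Put $(g_\eps,k_\eps)=\chi_0(g,k)+\sum_{l\geq1}\chi_l\,(g,k)*\rho_\eps$, where the $l$-th convolution is taken in the $l$-th chart.

In $\cG(g_\eps,k_\eps)$, the terms of type $Q$ converge in $L^{p/2}$. The terms in which a derivative falls on some $\chi_l$ have sum tending to zero in $L^{p/2}$, because $\sum\chi_l=1$. It remains to compare $A(g_\eps)\,\p(U*\rho_\eps)$ with $(A(g)\,\p U)*\rho_\eps$ in each chart. We have
\[
\|A(g_\eps)-A(g)\|_{L^p}=O(\eps),\qquad\eps\|\p(U*\rho_\eps)\|_{L^p}\to0 .
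\]
So by \eqref{commutator} the difference tends to zero in $L^{p/2}$. Hence
\[
\cG(g_\eps,k_\eps)=\chi_0\,\cG(g,k)+\sum_{l\geq1}\chi_l\,\cG(g,k)*\rho_\eps+o(1)\quad\text{in }L^{p/2},
\]
where components are taken in smooth $\mathring g$-orthonormal frames. In such frames the causal cone is a fixed convex cone, so convolution preserves causality. The part coming from $\cR$ converges in $L^{p/2}$.
\end{proof}

Next we turn a crease into a corner. Let $\Sg\times(-s_0,0]$ be a Fermi collar on the side $-$, with normal coordinate $s$.

\begin{lma}\label{bend}
Let $\bg$ be a smooth Lorentzian metric near $\{t=0\}$ in $\R\times\Sg\times(-s_0,0]$ which induces $(g,k)$ on $\{t=0\}$. Suppose $\p_t=N\vec n+X$ is future causal, and $\bG(Z,Z')\geq0$ for all future causal $Z,Z'$. For small $\delta$ there is a function $\varphi_\delta$ such that:
\begin{itemize}
\item $\varphi_\delta=0$ for $s=0$ and for $s\leq-\delta$, and $|d\varphi_\delta|\leq C$;
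\item the graph $t=\varphi_\delta$ is spacelike and satisfies the dominant energy condition;
\item its values of $H$ and $\omega$ along $\Sg$ are $H_-^f$ and $\omega_-^f$.
\end{itemize}
\end{lma}
\begin{proof}
Write $X^\nu=\la X,\nu\ra$. Modulo $T\Sg$ we have $\nu+a\p_t=(1+aX^\nu)\nu+aN\vec n$. This is a positive multiple of $\cosh f\,\nu+\sinh f\,\vec n$ when
\[
a=\frac{\tanh f}{N-X^\nu\tanh f}.
\]
At each point of $\Sg$, the slopes $a'$ with $|a'N|<1+a'X^\nu$ form an open interval containing $0$ and $a$.

Choose a smooth $\zeta$ on $(-\infty,0]$ which vanishes on $(-\infty,-1]$, with $\zeta(0)=0$, $\zeta'(0)=1$ and $-\eps\leq\zeta'\leq1$ for a small $\eps$. Put $\varphi_\delta=\delta a(x)\zeta(s/\delta)$. Its derivatives along $\Sg$ are $O(\delta)$, and its normal derivative $a\zeta'$ stays in a compact part of these intervals. So the graph is spacelike for small $\delta$. It inherits the energy condition from $\bg$, and along $\Sg$ its normal frame is the old one boosted by $f$.
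\end{proof}

Replace the collar by this graph and join the two sides in Fermi coordinates. Then \eqref{crease} becomes \eqref{corner}, and by Section \ref{cc} we get data with empty crease which satisfy the dominant energy condition. We call this \emph{bending}.

\begin{lma}\label{fill}
Let $(g,k)$ be smooth on $\hM$ and satisfy the hypotheses of Theorem \ref{main}, with $\mu>|J|$ on $\hM$ and $\theta<0$ on $\p M$. Then its end is the unique end of a data set without crease or boundary which has Lipschitz metric and bounded $k$ and satisfies the dominant energy condition.
\end{lma}
\begin{proof}
Let $S$ be a boundary component with $\theta^+<0$. Suppose we attach along $S$, as the side $-$, a compact Riemannian manifold $(\Omega,g_-)$ with $k_-=-\Lambda g_-$. For a large constant $\Lambda$ it has $J=0$, $\mu>0$ and $\theta^-_->0$. As the constant $f$ tends to $-\infty$, we get $a^+\to-\theta_+^+>0$ and $a^-\to\infty$, while $\beta_-+df-\beta_+$ is unchanged. So \eqref{nullform} holds for a suitable $f$. If instead $\theta^-<0$ on $S$, take $k_-=\Lambda g_-$ and $f\to+\infty$.

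If $\p M\neq\emptyset$, take two copies of $M$ and join the two copies of each $S$ by $S\times[0,1]$ in this way. Cut the end of the second copy along a large sphere, and fill in a ball in the same way. The result has one end and no boundary, and $\mu>|J|$ holds up to all creases.

Near a crease consider $\bg=-dt^2+g+2tk+t^2m$. At $t=0$, the spatial part of $\bG$ is $m-(\tr m)g$ plus terms independent of $m$. So we can choose $m$ to make it equal to $J\otimes J/\mu$. Then at $t=0$
\[
\bG=\mu^{-1}\,\bG(\vec n,\cdot)\otimes\bG(\vec n,\cdot),
\]
which is positive on pairs of nonzero future causal vectors. This persists for small $t$. Now bend all the creases.
\end{proof}

\section{Restoring the dominant energy condition}\label{restore}
Fix data as in Theorem \ref{main}. Put
\[
\cP u=-\Delta u-|k||\Na u|,\qquad\Theta=r^{2-n}-r^{3/2-n}.
\]
The Euclidean Laplacian of $\Theta$ is $-\frac{2n-3}4r^{-n-1/2}$, and $q>\frac12$. So we can fix $R$ such that $\{r\geq R\}$ misses $K_0\cup\Sg$, and on this set
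\begin{equation}\label{barrier}
\Theta>0,\qquad\p_r\Theta<0,\qquad\cP\Theta\geq c\,r^{-n-1/2}.
\end{equation}
Let $K$ be the compact region bounded by $S_R$. Put $\Gamma=\Sg\cup\p M\cup S_R$, and let $\cC$ be a closed collar of $\Gamma$ in $K$ which misses $K_0$.

Another asymptotically flat data set $(g',k')$ with crease $\Sg$ is called \emph{$\eps$-close} if it is within $\eps$ of $(g,k)$ in each of the norms
\[
C^0\times L^n\text{ on }K,\qquad C^1\times C^0\text{ on }\cC,\qquad C^1_{-q}\times C^0_{-1-q}\text{ on }\{r\geq R\}.
\]
Suppose $(g',k')$ is smooth on $\hM$. Let $\sigma=(|J'|-\mu')_+$. Let $\tau\geq0$ be the amount by which it fails to satisfy \eqref{crease} on $\Sg$, or $\theta\leq0$ on $\p M$. Define its \emph{deficit} by
\[
\cD(g',k')=\|\sigma\|_{L^{n/2}(K)}+\|\sigma\|_{L^{2n}(\cC)}+\sup_{r\geq R}r^{n+1/2}\sigma+\sup\tau .
\]

\begin{prop}\label{correct}
There are $\eps_0,C>0$ with the following property. Suppose $(g',k')$ is smooth on $\hM$ and $\eps_0$-close, and $\cD(g',k')<\delta\leq\eps_0$. Then there is a function $u>0$, continuous on $M$ and smooth on $\hM$, such that:
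\begin{itemize}
\item $u=1+a\Theta$ near infinity, with $0\leq a\leq C\delta$;
\item $(u^{4/(n-2)}g',\,u^{2/(n-2)}k')$ satisfies (1), (2) and (3) of Theorem \ref{main} with strict inequalities.
\end{itemize}
The energy and momentum of the new data are $E'+2a$ and $P'$.
\end{prop}
\begin{proof}
We drop the primes. All constants are uniform over $\eps_0$-close data; in particular \eqref{barrier} persists. Regard $S_R$ as a crease with $f=0$ and $\tau=0$. Define
\[
\kappa(u)=\min_\pm\big(e^{\pm f}\p_\nu u_--\p_\nu u_+\big)\ \text{ on }\Sg\cup S_R,\qquad\kappa(u)=-\p_\nu u\ \text{ on }\p M .
\]
Both $\cP$ and $\kappa$ are superadditive and positively homogeneous. By \eqref{conf} and $c_n>1$, it suffices to arrange
\begin{equation}\label{goal}
\cP u>\sigma u\quad\text{on }\hM,\qquad\kappa(u)>\tau u\quad\text{on }\Sg\cup\p M .
\end{equation}
Cutting along $\Sg\cup S_R$ divides $M$ into $\{r\geq R\}$ and finitely many compact pieces.

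\smallskip\noindent\emph{Step 1: the interior error.} On each compact piece we solve
\begin{equation}\label{weq}
\cP w=(\sigma+\delta)(2+w),\qquad w\geq0,\qquad w=0\text{ on the boundary}.
\end{equation}
We use the slicing estimate of \cite{BM}. Suppose $w\geq0$ vanishes on the boundary and $\cP w\leq F$. Let $C_S$ be the Sobolev constant. Choose levels $\infty=t_0>t_1>\dots>t_m=0$ such that the $L^n$ norm of $k$ on each set $\{t_i<w<t_{i-1},\ \Na w\neq0\}$ is at most $1/(2C_S)$. The number $m$ is bounded in terms of $C_S\|k\|_{L^n}$. Testing with $w_i=\min\{(w-t_i)_+,\,t_{i-1}-t_i\}$ gives
\[
\|\Na w_i\|_{L^2}\leq\tfrac12\sum_{j\leq i}\|\Na w_j\|_{L^2}+C_S\|F\|_{L^{2n/(n+2)}} .
\]
By induction, $\|\Na w\|_{L^2}\leq C\|F\|_{L^{2n/(n+2)}}$.

For \eqref{weq}, H\"older's inequality bounds the right side by $C\delta(1+\|\Na w\|_{L^2})$. Hence $\|\Na w\|_{L^2}\leq C\delta$ if $\eps_0$ is small. The same bound holds for solutions of
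\[
-\Delta w=s\big(|k||\Na w|+(\sigma+\delta)(2+|w|)\big),\qquad0\leq s\leq1,
\]
which are nonnegative by the maximum principle. The nonlinearity is Lipschitz, so elliptic regularity and the Leray--Schauder theorem \cite[Theorem 11.6]{GT} give a $C^{2,\alpha}$ solution of \eqref{weq}. Boundary $W^{2,2n}$ estimates in $\cC$ give $|\Na w|\leq C\delta$ on $\Gamma$. Extend $w$ by zero to $\{r\geq R\}$. Then $\kappa(w)\geq-C\delta$.

\smallskip\noindent\emph{Step 2: a supersolution with strict jumps.} Give $\{r\geq R\}$ the level $0$. The level of any other piece is the least number of interfaces crossed in reaching it from there. For a piece $\Omega$ of level $j\geq1$, let $\p_0\Omega\neq\emptyset$ be the part of its boundary adjacent to level $j-1$, and let $\p_1\Omega$ be the rest.

Define $v_j=0$ on levels below $j$ and $v_j=1$ on levels above $j$. On level $0$ put $v_0=\Theta/\Theta(R)$. On a piece $\Omega$ of level $j\geq1$, solve
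\[
\cP v_j=0,\qquad v_j=0\text{ on }\p_0\Omega,\qquad v_j=1\text{ on }\p_1\Omega,
\]
again by the Leray--Schauder theorem. Then $v_j$ is continuous on $M$, $0\leq v_j\leq1$, and $|\Na v_j|\leq C$ on $\Gamma$.

We claim that $|\p_\nu v_j|\geq c>0$ on $\p_1\Omega$. The function $z=1-v_j$ is positive in the interior, and $\Delta z=|k||\Na z|$. Let $\eta$ vanish near $\p_1\Omega$ and equal $1$ outside a thin collar of it. Testing with $\eta^2(z^{-1}-1)$ gives
\[
\int\eta^2|\Na\log z|^2\leq C\int(|k|^2+|\Na\eta|^2)\leq C .
\]
Since $\log z=0$ on $\p_0\Omega$, the Poincar\'e inequality bounds $\log z$ in $L^2$ outside the thin collar. The coefficients are uniformly controlled in $\cC$. Harnack's inequality and the Hopf barrier there prove the claim.

Consider a component of $\Gamma$ whose lowest adjacent level is $j$. Along it $v_j$ attains its maximum, so $\kappa(v_j)\geq c$. Also $\kappa(v_{j+1})\geq-C$, and all other $v_i$ are constant near it. So for a small fixed $\lambda>0$, the function $v=\sum\lambda^jv_j$ satisfies
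\[
0\leq v\leq2,\qquad\cP v\geq0,\qquad\kappa(v)\geq c\ \text{ on }\Gamma .
\]

\smallskip\noindent\emph{Step 3.} Put $u=1+w+\Lambda\delta v$. Fix $\Lambda$ large, and then $\eps_0$ so small that $\Lambda\delta v\leq1$. On the compact pieces, $\cP u\geq(\sigma+\delta)u$. On $\{r\geq R\}$, \eqref{barrier} gives $\cP u\geq c\Lambda\delta r^{-n-1/2}>\sigma u$. On $\Gamma$ we have $\kappa(u)\geq(c\Lambda-C)\delta>\tau u$. So \eqref{goal} holds away from $S_R$.

The inequalities are strict, and $u$ is constant on each component of $\Gamma$. Hence a $C^2$ approximation with the same boundary values makes $u$ smooth on each compact piece. Near $S_R$, since $\kappa(u)>0$, we have $u=\min(u_-,u_+)$, where $u_\pm$ are smooth extensions from the two sides. Replace this by a regularized minimum $m(u_-,u_+)$, with $m$ smooth and concave, $m\leq\min$, $m_1,m_2\geq0$ and $m_1+m_2=1$ for its partial derivatives. Then
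\[
\cP\big(m(u_-,u_+)\big)\geq m_1\cP u_-+m_2\cP u_+>\sigma\,m(u_-,u_+),
\]
which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}
Apply Lemma \ref{mollify} with $\cR=0$, in a set $O\subset K\setminus\cC$. The data $(g_\eps,k_\eps)$ are $\eps_0$-close, have energy and momentum $(E,P)$, and satisfy $\cD(g_\eps,k_\eps)\to0$.

Suppose first that $\Sg=\p M=\emptyset$. Proposition \ref{correct} gives smooth data with the dominant energy condition and with energy and momentum $(E+o(1),P)$. If the original end is regular, so are the new ones, and Theorem \ref{smooth} gives $E\geq|P|$. For a general end, apply Theorem \ref{density} to these smooth data and use the case just proved.

Now allow $\Sg$ and $\p M$. Let $(g',k')$ be smooth on $\hM$ and $\eps_0$-close, with $\cD(g',k')<\eps_0$. Apply Proposition \ref{correct}, then Lemma \ref{fill}, and then the previous paragraph. Letting $\delta$ decrease to $\cD(g',k')$, we obtain
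\begin{equation}\label{stable}
E'-|P'|\geq-C\,\cD(g',k').
\end{equation}
Taking $(g',k')=(g_\eps,k_\eps)$ and $\eps\to0$ proves the theorem.\qed

\section{A causal Killing field}\label{killing}
From now on $p>n$ and $E=|P|$. For $Y=(N,X)$ write
\[
V=N^2-|X|^2,\qquad\Phi=dN+k(X,\cdot).
\]

\begin{prop}\label{kid}
There is $Y=(N,X)\in W^{1,p}_{loc}(\hM)$, smooth up to $\p\hM$ outside $K_0$, such that:
\begin{itemize}
\item[(a)] $N>0$ and $N\geq|X|$ on $\hM$;
\item[(b)] $Y=Y_\infty+O^1(r^{-q})$ for a constant $Y_\infty\neq0$;
\item[(c)] $\mathcal L_Xg=-2Nk$, $\dv\Phi=0$ and $\mu V=0$, and the Killing development satisfies
\[
\mathbf{Ric}=\bG=\mu N^{-2}\,Y^\flat\otimes Y^\flat;
\]
\item[(d)] $X=\pm N\nu$ and $\Phi(\nu)=0$ on $\p M$.
\end{itemize}
\end{prop}

We first extend \eqref{stable} to errors which are distributions. Let $\cG$ denote the collection of
\[
(\mu,J)\text{ on }\hM,\qquad(H_-^f-H_+,\ \omega_+-\omega_-^f)\text{ on }\Sg,\qquad-\theta\text{ on }\p M .
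\]
The hypotheses of Theorem \ref{main} say that $\cG$ is causal, where for the last entry this means nonnegative.

For nearby data $(g',k')$ we define $\cG(g',k')$ in the same way, but compose $J'$ with the positive $g$-symmetric map $b$ satisfying $g'(b\,\cdot,b\,\cdot)=g$. On $\Sg$ we treat the tangential part likewise, using the induced metrics, and keep the unit normal component. So causality is always measured by $g$.

Let $\zeta$ be a cutoff supported in $K\setminus\cC$ and equal to $1$ near $K_0$. Let $\mathcal Z$ be the space of compactly supported collections $\cR$ of the same type as $\cG$ which are of class $W^{-1,p}$ and smooth outside $K_0$. We give it the norm
\[
\|\cR\|=\|\zeta\cR\|_{W^{-1,p}}+\|(1-\zeta)\cR\|_{L^{2n}(K)}+\sup_{r\geq R}r^{n+1/2}|\cR|+\sup_{\Sg\cup\p M}|\cR_\p| ,
\]
where $\cR_\p$ denotes the entries on $\Sg\cup\p M$.

\begin{lma}\label{rough}
Let $(g',k')$ be smooth outside $K_0$ and sufficiently close to $(g,k)$, both in the sense of Section \ref{restore} and in $W^{1,p}\times L^p$ on $K$. If $\cG(g',k')-\cR$ is causal and $\|\cR\|$ is small, then $E'-|P'|\geq-C\|\cR\|$.
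\end{lma}
\begin{proof}
Let $(\cR_0,\cR_1)$ be $\zeta\cR$, with the composition with $b$ undone. Solve a Dirichlet problem for $\Delta_{g'}$ on a neighbourhood of the support of $\zeta$, and cut off the solution. This gives $\phi$, supported in $K\setminus\cC$, with
\[
\|\phi\|_{W^{1,p}}+\|(n-1)\Delta_{g'}\phi-\cR_0\|_{L^p}\leq C\|\cR\| .
\]
In a chart, the tensor $S^{ij}=\p_iW^j+\p_jW^i-\delta^{ij}\p_lW^l$ satisfies $\p_iS^{ij}=\sum_i\p_i^2W^j$. So a partition of unity, the Euclidean Poisson equation and cutoffs give a symmetric tensor $S$, supported in $K\setminus\cC$, with
\[
\|S\|_{L^p}+\|\dv_{g'}S+\cR_1\|_{L^{p/2}}\leq C\|\cR\| .
\]
Replace $\pi'$ by $\pi'+S$, and then make the conformal change by $e^\phi$. By \eqref{conf}, this replaces $\zeta\cR$ by an error of size $C\|\cR\|$ in $L^{p/2}\subset L^{n/2}$, supported in $K\setminus\cC$. Lemma \ref{mollify}, with exponent $n$, then gives smooth data with $\cD\leq C\|\cR\|+o(1)$. Apply \eqref{stable}.
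\end{proof}

\begin{proof}[Proof of Proposition \ref{kid}]
\emph{Step 1: the multiplier.} Consider compactly supported variations $(h,\ell)\in W^{1,p}\times L^p$ of $(g,k)$. We require that they are smooth up to $\p\hM$ outside $K_0$, and that $h_+=h_-$ on $T\Sg$. Let $\Psi(h,\ell)\in\mathcal Z$ be the derivative of $\cG(g+th,k+t\ell)$ at $t=0$. On $\hM$ it equals $(\dot\mu,\ \dot J-\frac12h(J^\sharp,\cdot))$.

Let $\bar\Theta$ be smooth, constant near $K$, and equal to $r^{2-n}+r^{3/2-n}$ for large $r$. As in \eqref{barrier}, $\Delta\bar\Theta\geq|k||\Na\bar\Theta|$ near infinity. So there is a smooth $\chi_0\geq0$, compactly supported in $\{r>R\}$, with $\chi_0\geq2c_n(|k||\Na\bar\Theta|-\Delta\bar\Theta)$. Put $T_*=(\chi_0,0)\in\mathcal Z$.

Let $T\in\mathcal Z$ be causal. Let $\chi$ stand for two independent smooth compactly supported multipliers, one on $\hM$ and one on $\Sg\cup\p M$. Put
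\[
\cR=\Psi(h,\ell)+\chi\cG-T-T_* .
\]
Then
\[
\cG(g+th,k+t\ell)=(1-t\chi)\cG+tT+tT_*+t\cR+O(t^2).
\]
For small $t>0$, make the conformal change with $u=1-t\bar\Theta$. By \eqref{conf}, the new terms together with $tT_*$ are causal up to $O(t^2)$ in $\mathcal Z$. The energy becomes $E-2t$ and $P$ is unchanged. Lemma \ref{rough} gives $-2t\geq-C(t\|\cR\|+O(t^2))$, so $\|\cR\|\geq2/C$.

Thus $T_*$ has positive distance from the convex cone $\{\Psi(h,\ell)+\chi\cG-T\}$. By the Hahn--Banach theorem there is a bounded functional $\mathcal Y$ on $\mathcal Z$ with
\begin{equation}\label{multiplier}
\mathcal Y(\Psi(h,\ell))=0,\qquad\mathcal Y(\chi\cG)=0,\qquad\mathcal Y(T)\geq0,\qquad\mathcal Y(T_*)>0 .
\end{equation}
On $\hM$ it is represented by a nonzero pair $Y=(N,X)$ with $N\geq|X|$. This pair is of class $W^{1,p'}$ near $K_0$, where $p'=p/(p-1)$. It is a measure elsewhere, and an integrable function near $\p\hM$. On $\Sg\cup\p M$ the functional is represented by measures.

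\smallskip\noindent\emph{Step 2: interior equations.} For $h=0$ we have $\Psi=(-\la k,\dot\pi\ra,\ \dv\dot\pi)$. For $(h,\ell)=(2\phi g,\phi k)$, \eqref{conf} gives
\[
\Psi=-2\phi(\mu,J)+(n-1)(-\Delta\phi,\ k(\Na\phi,\cdot)).
\]
So \eqref{multiplier} yields
\begin{equation}\label{kideq}
\mathcal L_Xg=-2Nk,\qquad\dv\Phi=0 .
\end{equation}
This system is elliptic, so $Y$ is smooth in the interior outside $K_0$. Near $K_0$, suppose $Y\in L^s$. Korn's inequality and the $L^r$ theory for $\Delta_g$ give $Y\in W^{1,r}$ with $\frac1r=\frac1s+\frac1p$. Since $p>n$, finitely many iterations give $Y\in W^{1,p}$.

Outside $K_0$, general variations $h$ express $\Na^2N-(\Delta N)g$ linearly in terms of $Y$ and $\Na Y$. The first equation in \eqref{kideq} does the same for $\Na^2X$. Thus
\begin{equation}\label{ode}
\Na^2Y=A_1\cdot\Na Y+A_0\cdot Y,\qquad A_1=O(r^{-1-q}),\quad A_0=O(r^{-2-q}),
\end{equation}
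with coefficients smooth up to $\p\hM$. Integrating along normal geodesics shows that $Y$ is smooth up to $\p\hM$.

\smallskip\noindent\emph{Step 3: boundary conditions.} Let $\bar Y=(\bar N,\bar X)$ represent $\mathcal Y$ on $\Sg$. Its pairing with $\cG$ is
\[
\big[H_-\bar N^f-\pi_-(\bar X^f,\nu)\big]-\big[H_+\bar N-\pi_+(\bar X,\nu)\big]-df(\bar X^\top).
\]
Repeat the two variations of Step 2 with support meeting $\Sg$, taking $\phi$ continuous and smooth on each side. Integrating by parts, we get
\begin{gather*}
\int_\Sg\dot\pi_+(\nu,\bar X-X_+)-\dot\pi_-(\nu,\bar X^f-X_-)=0,\\
\int_\Sg(N_+-\bar N)\p_\nu\phi_+-(N_--\bar N^f)\p_\nu\phi_--\phi\,(\Phi_+(\nu)-\Phi_-(\nu))=0 .
\end{gather*}
Hence $Y_-=Y_+^f$ and $\Phi_+(\nu)=\Phi_-(\nu)$. On $\p M$, a multiplier $\lambda$ gives $-\lambda\theta^\pm=-[H\bar N-\pi(\bar X,\nu)]$ with $\bar Y=\lambda(1,\pm\nu)$. The same computation, with only the side $+$, gives (d).

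Since $|X|\leq N$, the equation $\dv\Phi=0$ reads $\dv(\Na N+NB)=0$ with $|B|\leq|k|\in L^p$. By Harnack's inequality \cite{St}, on each component of $\hM$ either $N\equiv0$ or $N>0$ in the interior. Suppose the latter holds and $N$ vanishes at a boundary point. Near it \eqref{kideq} gives $|\Delta N|\leq CN$. By Hopf's lemma the inward derivative of $N$ there is positive. Also $X=0$ there, so $\Phi(\nu)=\p_\nu N$.

On $\p M$ this contradicts (d). On $\Sg$, $N$ also vanishes at this point on the other side, where its inward derivative is nonnegative. This contradicts $\Phi_+(\nu)=\Phi_-(\nu)$. So $N>0$ up to the boundary. By $Y_-=Y_+^f$, positivity passes across $\Sg$. This proves (a).

\smallskip\noindent\emph{Step 4: asymptotics.} Gronwall's inequality along rays, applied to \eqref{ode}, shows that $\p Y$ is bounded. So $\p Y$ has a limit at infinity, which is zero because $N\geq|X|$. Inserting these bounds repeatedly in \eqref{ode} gives $Y=Y_\infty+O^1(r^{-q})$. If $Y_\infty=0$, then $m(r)=\sup_{|x|\geq r}(|Y|+|x||\p Y|)$ satisfies $m(r)\leq Cr^{-q}m(r)$. So $Y$ vanishes near infinity, contrary to (a). This proves (b).

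\smallskip\noindent\emph{Step 5: the Einstein tensor.} By \eqref{multiplier}, $\mu N+J(X)=0$ as a measure. Since $|J|\leq\mu$ and $|X|\leq N$, this forces $J=-\mu X^\flat/N$ and $\mu V=0$.

Fix $N$ and the vector field $X$. The functional $\int(\mu N+J(X))\,dV$ is stationary in $k$ at $k=-\mathcal L_Xg/2N$. At this value of $k$ it equals, up to a divergence,
\[
\tfrac12\int N\big(R_g+|k|^2-(\tr_gk)^2\big)\,dV,
\]
which is the Einstein--Hilbert action of the Killing development per unit time. Varying $g$ gives, for $h$ supported in the interior,
\[
\int\Big(N\dot\mu+\dot J(X)+\tfrac12(\tr h)(\mu N+J(X))\Big)dV=-\tfrac12\int N\la\bG|_{T\hM},h\ra\,dV .
\]
This identity holds for smooth $(g,N,X)$, and so for $W^{1,p}$ ones. By \eqref{multiplier}, its left side is $\frac12\int h(J^\sharp,X)\,dV$. Thus $\bG|_{T\hM}=\mu N^{-2}X^\flat\otimes X^\flat$. Together with the values of $\mu$ and $J$, this gives $\bG=\mu N^{-2}Y^\flat\otimes Y^\flat$. Its trace is zero since $\mu V=0$, which proves (c).
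\end{proof}

\section{Parallel spinors}\label{spinors}
In this section $\Sg=\emptyset$ and $M$ is spin. The spinor bundle of $\cT$ carries a Clifford multiplication $c$, with $c(Z)^2=-\la Z,Z\ra$. It also carries a parallel Hermitian form $(\cdot,\cdot)$ for which $c(Z)$ is symmetric and $|\psi|^2=(c(\vec n)\psi,\psi)$ is positive definite.

The current $Y_\psi$ is defined by $-\la Y_\psi,Z\ra=(c(Z)\psi,\psi)$, and is future causal. If $Z\neq0$ is null and $c(Z)\psi=0$, then $Y_\psi$ is a multiple of $Z$. Put $W=E\vec n-P$.

We use Witten's theorem \cite{W,PT,BaC}. For smooth data with the dominant energy condition and $\p M=\emptyset$, and for each constant spinor $\psi_0$ on the end, there is a spinor $\psi$ with $\psi-\psi_0$ in the homogeneous space $\dot H^1$ of the end and
\begin{equation}\label{witten}
\int_M|D\psi|^2\leq C_n\,(c(W)\psi_0,\psi_0).
\end{equation}
For $n=3$ the same holds with weakly trapped boundary \cite{GHHP,BaC}. In that case $c(\vec n\pm\nu)\psi=0$ on $\p M$, the sign being determined by the type of each component.

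\begin{lma}\label{parallel}
Suppose $\p M=\emptyset$ or $n=3$. Every constant spinor with $c(W)\psi_0=0$ is the limit at infinity of a parallel spinor $\psi$, which satisfies $c(\vec n\pm\nu)\psi=0$ on $\p M$.
\end{lma}
\begin{proof}
Let $(g_j,k_j)$ be the smooth data given by Lemma \ref{mollify} and Proposition \ref{correct}, with $\eps,\delta\to0$. In \eqref{weq} we have $\sigma\to0$ in $L^{p/2}$, and the first order coefficients are bounded in $L^p$. Since $p>n$, the $W^{2,p/2}$ estimates show that $w\to0$, and that $v$ stays bounded, in $W^{1,p}(K)$. So $(g_j,k_j)\to(g,k)$ in $W^{1,p}_{loc}\times L^p_{loc}$, with uniform decay at infinity, and $W_j\to W$.

Identify the spinor bundles by the maps $b$ of Section \ref{killing}. Then $D^j\to D$ in $L^p_{loc}$, and \eqref{witten} gives spinors with $\|D^j\psi_j\|_{L^2}\to0$. On the end the connection forms are $O(r^{-1-q})$, hence square integrable. By Hardy's inequality, $\psi_j-\psi_0$ is bounded in $\dot H^1(\{r\geq R_1\})$ for large $R_1$.

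On the compact region bounded by $S_{2R_1}$ we have $\|\psi_j\|_{H^1}\leq C(\|D^j\psi_j\|_{L^2}+\|\psi_j\|_{L^2})$. If the $L^2$ norms there were unbounded, normalizing would give in the limit a nonzero parallel spinor which vanishes on an open set. This is impossible by Section \ref{cc}. So a subsequence converges weakly in $H^1_{loc}$ to the required spinor.
\end{proof}

\begin{cor}\label{tensors}
Suppose $\p M=\emptyset$. If $E=0$, then $\cT$ has a parallel orthonormal frame. If $E>0$, then $\cT$ and $\Lambda^2\cT$ have parallel sections with limits $W$ and $W\wedge e$, for every constant vector $e\perp W$.
\end{cor}
\begin{proof}
Let $S_0=\ker c(W)$. By Lemma \ref{parallel}, each endomorphism $\psi_0\,(\cdot,\psi_0')$ with $\psi_0,\psi_0'\in S_0$ is the limit of a parallel one. If $W=0$, these span all endomorphisms.

If $W\neq0$, then $S_0=\operatorname{im}c(W)=S_0^\perp$. So they span the endomorphisms which have image in $S_0$ and vanish on $S_0$. These include $c(W)$ and $c(W)c(e)$.

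Now apply equivariant left inverses of Clifford multiplication by vectors and by bivectors. Inner products of parallel sections are constant, so orthonormality is inherited from infinity.
\end{proof}

\section{Topology in the case of equality}\label{topology}
In this section $\Sg=\emptyset$, and $M$ is not assumed to be spin.

\begin{prop}\label{top}
$M$ is diffeomorphic to $\R^n$. In particular $\p M=\emptyset$.
\end{prop}

\begin{lma}\label{flow}
Suppose $\xi$ is a continuous, closed, nowhere vanishing one-form on $M$ which is smooth outside $K_0$, vanishes on $T\p M$, and tends to $dx^n$ at infinity. Then $M$ is diffeomorphic to $\R^n$.
\end{lma}
\begin{proof}
Near $K_0$, $\xi$ is a smooth closed form plus the differential of a $C^1$ function. On the end it is exact. Approximating and cutting off these primitives, we may assume that $\xi$ is smooth and equals $dx^n$ outside a compact set.

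Choose a vector field $Z$ with $\xi(Z)=1$ which equals $\p_n$ outside a compact set. Its flow preserves $\xi$ and is transverse to $\p M$. Take $L$ so large that $\xi=dx^n$ and $Z=\p_n$ for $r\geq L$, and let $\Pi_\pm=\{x^n=\pm L\}$.

Let $A\subset\Pi_-$ be the set of points whose flow line stays in the interior for time $2L$ and then lies on $\Pi_+$. It contains all points far from the axis. It is open, because $\Pi_\pm$ are leaves of $\xi$ and the flow maps leaves to leaves. It is closed, because if a limiting flow line met $\p M$, then so would its neighbours, by transversality. So $A=\Pi_-$.

The flow therefore defines a local diffeomorphism from $\Pi_-\times\R$ to the interior of $M$. It is injective, since backward flow lines from $\Pi_-$ do not return to $\Pi_-$. Its image is the union of a compact set and the closed set $\{|x^n|\geq L\}\cup\{|(x^1,\dots,x^{n-1})|\geq L\}$. Thus the image is open and closed in $M$.
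\end{proof}

Let $Y$ be given by Proposition \ref{kid}. We identify forms on $M$ with their pullbacks to $\R\times M$, so that $Y^\flat=X^\flat-V\,dt$. Put $\Omega=dX^\flat$. From \eqref{kideq},
\begin{equation}\label{dV}
dV=2N\Phi-\Omega(\cdot,X).
\end{equation}
Let $\eta_\varrho$ be a cutoff equal to $1$ for $r\leq\varrho$ and to $0$ for $r\geq2\varrho$, with $|\Na\eta_\varrho|\leq C/\varrho$.

\begin{lma}\label{maxwell}
$V$ is constant. If $V>0$, then $\Omega=0$. If $V=0$, then $\Omega=\alpha\wedge X^\flat$ for a one-form $\alpha\in L^p_{loc}$ with $\alpha(X)=0$ and $\dv(N\alpha)=0$.
\end{lma}
\begin{proof}
Since $Y$ is Killing and $\mathbf{Ric}(Y,\cdot)=0$, the two-form $dY^\flat=\Omega-dV\wedge dt$ is divergence free. Hence
\[
\int_M\la dY^\flat,d\xi\ra_\bg\,N\,dV_g=0
\]
for every $t$-independent one-form $\xi\in W^{1,p}$ with compact support in $M$. There is no boundary term. Indeed, by (d) and \eqref{dV} we have $V=0$ and $dV=0$ on $\p M$. So the conormal of $\R\times\p M$ is a multiple of $Y^\flat$, and $\iota_YdY^\flat=dV=0$ there.

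Let $z$ be a smooth function equal to $X_\infty\cdot x$ near infinity, and take
\[
\xi=\eta_\varrho\big(X^\flat-dz+(V-V_\infty)\,dt\big).
\]
The terms containing $d\eta_\varrho$ are $O(\varrho^{n-2-2q})$, which tends to zero. The remaining integrand is
\[
\la\Omega-dV\wedge dt,\ \Omega+dV\wedge dt\ra_\bg=|\Omega|_\bg^2-|dV\wedge dt|_\bg^2 .
\]
Therefore, with $|\Omega|^2=\sum_{i<j}\Omega_{ij}^2$,
\[
\int_M\Big(|\Omega|^2-N^{-2}|\iota_X\Omega|^2+N^{-2}|\Na V|^2\Big)N\,dV_g=0 .
\]
Since $|\iota_X\Omega|\leq|X||\Omega|\leq N|\Omega|$, it follows that $\Na V=0$ and $|\iota_X\Omega|=N|\Omega|$. This gives the stated form of $\Omega$. If $V=0$, then \eqref{dV} gives $2\Phi=N\alpha$, so $\dv(N\alpha)=0$.
\end{proof}

\begin{lma}\label{bochner}
If $V=0$ and $p\geq4$, then $\Omega=0$.
\end{lma}
\begin{proof}
Let $\mathcal H=\ker X^\flat\subset TM$. Let $Z$ be a compactly supported $W^{1,p}$ section of $\mathcal H$, smooth near $\p M$, extended independently of $t$. Let $B$ be its covariant derivative with respect to $\bg$, regarded as an endomorphism.

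The covariant derivative of $Y^\flat$ is $\frac12\alpha\wedge Y^\flat$. Since $[Y,Z]=0$ and $\la Y,Z\ra=0$, we get
\[
BY=\tfrac12\alpha(Z)Y,\qquad\la B\,\cdot,Y\ra=\tfrac12\alpha(Z)\la\cdot,Y\ra .
\]
So $B$ preserves the flag $\R Y\subset Y^\perp$. Its diagonal blocks are $\frac12\alpha(Z)$, the matrix $B_{ab}=\la\Na_{e_a}Z,e_b\ra$ in an orthonormal frame of $\mathcal H$, and $\frac12\alpha(Z)$. Hence
\[
\tr B^2=\tfrac12\alpha(Z)^2+\sum_{a,b}B_{ab}B_{ba}\geq\tfrac12\alpha(Z)^2-\big|dZ^\flat|_{\mathcal H}\big|^2 .
\]
Also $\tr B=N^{-1}\dv_g(NZ)$, and $\mathbf{Ric}(Z,Z)=0$ by (c). Now integrate the identity
\[
\dv_\bg\big((\tr B)Z-BZ\big)=(\tr B)^2-\tr B^2-\mathbf{Ric}(Z,Z).
\]
The vector field on the left lies in $Y^\perp$, which is tangent to $\R\times\p M$, so there is no boundary term. We obtain
\begin{equation}\label{reilly}
\tfrac12\int_M\alpha(Z)^2N\leq\int_M\Big(N^{-2}\big(\dv_g(NZ)\big)^2+\big|dZ^\flat|_{\mathcal H}\big|^2\Big)N .
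\end{equation}

We wish to take $Z=\eta_\varrho\alpha^\sharp$. Differentiating $dX^\flat=\alpha\wedge X^\flat$ gives $d\alpha\wedge X^\flat=0$, that is, $d\alpha|_{\mathcal H}=0$. So for this $Z$,
\[
\dv_g(NZ)=N\alpha(\Na\eta_\varrho),\qquad dZ^\flat|_{\mathcal H}=(d\eta_\varrho\wedge\alpha)|_{\mathcal H}.
\]
In local $W^{1,p}$ frames of $\mathcal H$, both expressions are first order operators in the components of $Z$. Their leading coefficients are in $W^{1,p}$ and their other coefficients in $L^p$. Mollify the components near $K_0$, using a partition of unity. By \eqref{commutator}, both expressions converge in $L^{p/2}\subset L^2$, and so does $\alpha(Z)$. Thus \eqref{reilly} holds for $Z=\eta_\varrho\alpha^\sharp$, and gives
\[
\tfrac12\int_M\eta_\varrho^2|\alpha|^4N\leq\int_M|\Na\eta_\varrho|^2|\alpha|^2N=O(\varrho^{n-4-2q}).
\]
Letting $\varrho\to\infty$, we get $\alpha=0$.
\end{proof}

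\begin{proof}[Proof of Proposition \ref{top}]
If $n=3$, then $M$ is spin. Choose $\psi_0\neq0$ annihilated by a null vector, taking this vector to be $W$ if $W\neq0$. The current $(N,X)$ of the spinor from Lemma \ref{parallel} is parallel, null and nowhere zero, and $X$ is normal to $\p M$. Since $\Na X=-Nk$ is symmetric, $X^\flat$ is closed. After a rotation and a scaling, Lemma \ref{flow} applies.

Let $n\geq4$, so that $p>4$. If $V=0$, Lemma \ref{flow} applies to $X^\flat$ by Lemma \ref{bochner}.

If $V>0$, then $\p M=\emptyset$ by (d), and $\mathbf{Ric}=0$ by (c). Since $X^\flat$ is closed,
\[
\bg=-V(dt-X^\flat/V)^2+\hat g,\qquad\hat g=g+V^{-1}X^\flat\otimes X^\flat,
\]
is locally a product. So the complete $W^{1,p}$ metric $\hat g$ is weakly Ricci flat, and therefore smooth in harmonic coordinates. It tends to a constant metric at infinity, so its asymptotic volume ratio is $1$. By the Bishop--Gromov theorem, $(M,\hat g)$ is Euclidean space.
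\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{pfrigid}
\subsection{Removing the crease}
Let $Y$ be given by Proposition \ref{kid}. By (a) and (c), its Killing development near $\Sg$ satisfies the hypotheses of Lemma \ref{bend}. Bending gives, for each small $\delta$, data with empty crease and with the same end. By Proposition \ref{top}, $M$ is diffeomorphic to $\R^n$. So Corollary \ref{tensors} applies to the bent data.

Translation in $t$ identifies the bundle $\cT$ of the bent data with that of the original data, including the gluing along $\Sg$. The two connections differ by $d\varphi_\delta\otimes\Na^\bg Y$. This is bounded and supported in $\{-\delta\leq s\leq0\}$, so it tends to zero in $L^p$.

Consider the parallel sections of the bent data with a given limit at infinity. They agree on the end, and by the logarithmic estimate of Section \ref{cc} they are bounded in $W^{1,p}_{loc}$ uniformly in $\delta$. Letting $\delta\to0$, we see that the conclusion of Corollary \ref{tensors} holds for the original bundle $\cT$ over $M$.

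\subsection{The case $E=0$}
A parallel orthonormal frame identifies $\cT$ with $M\times\R^{n,1}$. The inclusion $T\hM\subset\cT$ becomes an $\R^{n,1}$-valued one-form. It is closed on $\hM$, since $k$ is symmetric, and its tangential part is continuous across $\Sg$. So it is the differential of a Lipschitz map $\iota:M\to\R^{n,1}$, of class $W^{2,p}_{loc}$ on $\hM$. By construction, $\iota$ is isometric with second fundamental form $k$.

Compose $\iota$ with the projection to $\R^n$. The result is a local homeomorphism. This holds also along $\Sg$, because $\nu_-$ and $\nu_+$ differ by a boost, and so lie on the same side of the span of $T\Sg$ and the time axis. The composition does not decrease lengths, and $M$ is complete. So it is a covering map, and hence a homeomorphism. This proves (i).

\subsection{The case $E>0$}
Rotate the coordinates so that $W=E(\vec n+\p_n)$. Now let $Y$ and $\Xi_1,\dots,\Xi_{n-1}$ denote the parallel sections with limits $\vec n+\p_n$ and $(\vec n+\p_n)\wedge\p_a$. Algebraic relations between their limits hold everywhere, by Section \ref{cc}. Hence $Y=(N,X)$ is null, and $\Xi_a=Y\wedge e_a$ with $e_a$ orthonormal, tangent to $\hM$ and orthogonal to $X$.

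As before, $X=\Na u$ for a function $u$. The equation $DY=0$ gives $\Na^2u+|\Na u|\,k=0$, and the Killing development is
\[
\bg=g+2\,du\,dt .
\]
The Killing field $Y$ is parallel for $\bg$, since $Y^\flat=du$ is closed. So covariant differentiation along $Y$ agrees with $\mathcal L_Y$, and the $t$-independent extensions of the $\Xi_a$ are parallel too.

The curvature operator therefore annihilates $Y$ and maps each $e_a$ into $\R Y$. By pair symmetry, $\mathbf{Rm}(Z,Z')=0$ for $Z,Z'\perp Y$. Thus $\bg$ is a pp-wave, and $\bG=\mu N^{-2}du^2$ satisfies the dominant energy condition.

If $\Sg\neq\emptyset$, bend once more, this time inside $\bg$. The development of the bent data is a pp-wave of class $W^{1,p}_{loc}$ on $\R\times M$. It contains the original data as the graph $t=-\varphi_\delta$.

\subsection{The decay rate}
It remains to exclude $E>0$ when $q>n-3$. Write $x=(y,x^n)$, and let $a,b$ run from $1$ to $n-1$. Since $e_a=\p_a+O(r^{-q})$, the Codazzi equation in the pp-wave gives
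\begin{equation}\label{codazzi}
\p_ak_{ab}-\p_bk_{aa}=O(r^{-2-2q}).
\end{equation}
As $\p_j\pi_{nj}$ is integrable on the end, we may compute $P_n$ on the cylinders $\{|y|\leq\varrho,\ |x^n|\leq L\}$, letting first $\varrho\to\infty$ and then $L\to\infty$. The lateral flux is $O(L\varrho^{n-3-q})$. On the caps, $\pi_{nn}=-k_{aa}+O(r^{-1-2q})$. Define
\[
\gamma_a(y,x^n)=-\int_1^\infty k_{ab}(sy,x^n)\,y^b\,ds .
\]
On the caps $\gamma$ is bounded, and \eqref{codazzi} gives
\[
\p_a\gamma_a=k_{aa}+O\big(|y|^{-1}(L+|y|)^{-2q}\big).
\]
Both error terms have integral $O(L^{n-2-2q})$ over the caps. By the divergence theorem, the total flux through the caps is
\[
-\int_{|y|=\varrho}\big(\gamma_a(y,L)-\gamma_a(y,-L)\big)\frac{y^a}\varrho+O(L^{n-2-2q}).
\]
On the lateral boundary $\p_n\gamma=O(\varrho^{-1-q})$, so this integral is $O(L\varrho^{n-3-q})$. Hence $P_n=0$ if $q>n-3$. This contradicts $P_n=-E<0$, and the proof of Theorem \ref{rigid} is complete.\qed

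\end{document}
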